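\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{observation}[definition]{Observation}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Ruled surfaces with general moduli]{Ruled surfaces with general moduli and a Brill--Noether theorem for quadrics}
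\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a general complex curve of genus $g\geq 2$ and $Q$ a smooth quadric of dimension $n\geq 3$. For $d\geq g+n$ we prove that every component of the space of maps $C\to Q$ of degree $d$ has the expected dimension, apart from those consisting of maps into linear subspaces of $Q$. This answers a question of Lian in that range. It is deduced from a bound, valid in all degrees, for the family of all quadrics containing $C$. Applications are the injective case of the strong maximal rank conjecture for quadrics in $\PP^r$ when $d\geq g+r-1$, and the number of parameters of each type of ruled surface in $\PP^3$ of degree $d\geq g+4$ with general moduli. The proof uses orthogonal bundles on a K3 surface.
\end{abstract}

\maketitle

\section*{Motivation and History}

A ruled surface in $\PP^3$ is a curve on the Klein quadric $Gr(2,4)\subset\PP^5$. Cayley and Cremona listed the ruled surfaces of degree 4, and Edge \cite{Ed} continued with degrees 5 and 6. The list of quartics was corrected and completed by Polo-Blanco, van der Put and Top \cite{PPT}. Two of their invariants make sense in every degree: the span of the curve in $\PP^5$, and the tangent spaces of $Gr(2,4)$ containing this span. What takes the place of the list in arbitrary degree and genus is the question of which families occur, and on how many parameters they depend.

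For a general curve mapping to a projective space the answer is the Brill--Noether theorem \cite{GH}. Scrolls over a general curve have been studied by Calabri, Ciliberto, Flamini and Miranda \cite{CCFM}, in degrees above $2g$. Ruled surfaces in $\PP^3$ appear already in degrees close to $g$, and there one needs a Brill--Noether theorem with a quadric as target.

\bigskip

Let $Q\subset\PP^{n+1}$ be a smooth quadric, $n\geq3$, and let $C$ be a general curve of genus $g$. The expected dimension of the space $\Mor_d(C,Q)$ of maps of degree $d$ is $n(d+1-g)$. Lian \cite[Theorem 1.1.1]{Lian} recently proved that an unobstructed nondegenerate map exists if and only if
\begin{equation}\label{lian}
\rho(g,n+1,d)\geq0\quad\mbox{and}\quad d\geq g+\left\lfloor\tfrac{n+1}{2}\right\rfloor+1 ,
\end{equation}
where $\rho(g,r,d)=g-(r+1)(g-d+r)$. This gives one component of the expected dimension. He leaves open whether \emph{every} component of nondegenerate maps has that dimension.

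The question is tied to the strong maximal rank conjecture of Aprodu and Farkas \cite{AF}, which predicts the dimension of the locus of linear series that satisfy an unexpected quadratic relation. Teixidor i Bigas \cite{Tei} showed that there are no such relations for $d\leq g+1$. Bakker and Farkas \cite{BF}, using sheaves on K3 surfaces, excluded $n=3$, $d=g+2$ for odd $g\geq11$. The exclusion of $n=5$, $d=g+3$ for $g=22,23$ is the difficult step in the proof that $\overline{\mathcal M}_{22}$ and $\overline{\mathcal M}_{23}$ are of general type \cite{FJP,LOTZ}. Kad{\i}k\"oyl\"u \cite{Kad} found the dimension of the variety of quadrics of given rank through a \emph{general} series of speciality at most 1. Robu \cite{Rob} settled the conjecture in $\PP^3$, and produced one component of the expected dimension in $\PP^4$.

\bigskip

The first aim of this paper is the following statement (Theorem~\ref{main}).

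\smallskip
\noindent{\it For $g\geq2$ and $d\geq g+n$, every component of $\Mor_d(C,Q)$ that does not consist of maps into linear subspaces of $Q$ has dimension $n(d+1-g)$.}
\smallskip

\noindent Behind it is a bound for the family of all quadrics containing $C$, which holds for every $d$ (Theorem~\ref{bound}). This bound also gives the injective case of the strong maximal rank conjecture for quadrics in $\PP^r$, in the form of \cite{Rob}, for all $d\geq g+r-1$ (Corollary~\ref{smrc}).

We do not answer Lian's question completely. For $d<g+n$ we only prove that the excess dimension is at most $\binom{g+n+1-d}{2}$. We also do not prove that the components are reduced.

The proof has four steps.\\
(1). Place $C$ on a K3 surface $S$, and use a map $C\to Q$ to modify the trivial orthogonal bundle on $S$ along $C$. The result $W$ is semistable.\\
(2). Show that the stable factors of $W$, together with a 0-cycle, determine the map up to finitely many projective equivalence classes.\\
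(3). Show that these data move in an isotropic subvariety of a symplectic variety.\\
(4). For special line bundles, gain further conditions by moving $C$ in its linear system.

The use of a K3 surface, and the sheaves $F$ and $N$ below, go back to Lazarsfeld \cite{Laz}. The symplectic form is Mukai's \cite{Muk}. Step (2) is modelled on the algebraic construction of the Donaldson--Uhlenbeck compactification \cite[\S 8.2]{HL}. The Grassmannians of step (4) occur in the work of Markman \cite{Mar} and of Bayer \cite{Bay} on ordinary linear series. The new ingredient is the orthogonal bundle $W$.

\bigskip

The other aim is the case $Q=Gr(2,4)$. Write $P(f)\subset\PP^5$ for the span of $f:C\to Gr(2,4)$, and put $\chi=d+1-g$. For $d\geq g+4$, a ruled surface with base $C$ which is neither a cone nor a plane has one of the following types. Each type that occurs has the stated pure dimension (Corollary~\ref{ruled}).

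\begin{center}
$\begin{array}{|c|c|l|c|}\hline
\dim P(f)&\mbox{tangent spaces}&\mbox{the rulings}&\mbox{parameters}\\
&\mbox{containing }P(f)&&\\ \hline
5&0&\mbox{lie in no linear complex}&4\chi\\ \hline
4&0&\mbox{lie in a smooth linear complex}&3\chi+5\\ \hline
4&1&\mbox{meet one line}&3\chi+4\\ \hline
3&2&\mbox{meet two skew lines}&2\chi+8\\ \hline
3&1&\mbox{meet two infinitely near lines}&2\chi+7\\ \hline
2&\infty&\mbox{cover a regulus}&\chi+9\\ \hline
\end{array}$
\end{center}

\section{Curves on a quadric}

\subsection{Maps and quadratic relations}
The base field is $\mathbb C$, and $C$ is a smooth projective curve of genus $g\geq2$ with canonical bundle $K$. Fix $d$ and put
\[\chi=d+1-g,\qquad \tau=\frac{\chi(\chi-3)}2,\]
\[e(k,\chi)=(k-2)\chi-\binom k2=\tau-\binom{\chi-k+1}2 .\]
Note that $e(k,\chi)$ is nondecreasing in $k$ for $k\leq\chi+1$. A variety whose dimension is bounded by a negative number is understood to be empty.

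For $L\in\Pic^d(C)$ let $I(L)$ be the kernel of $\Sym^2H^0(L)\to H^0(L^2)$. Let $\cI(C)$ be the variety of pairs $(L,[q])$ with $[q]\in\PP I(L)$. Let $V$ be a vector space with a nondegenerate symmetric form $(\ ,\ )$, and let $Q\subset\PP(V)$ be the quadric of isotropic lines.

\medskip
\noindent{\bf List of properties of $\cI(C)$.}
\begin{enumerate}
\item[(i)] A nonzero $q\in I(L)$ has rank $\geq3$, since a tensor of rank 1 or 2 is a product of two sections. Its \emph{support} is the smallest subspace $V_q\subset H^0(L)$ with $q\in\Sym^2V_q$.
\item[(ii)] $\cI(C)$ is projective. Indeed, for an effective divisor $D_0$ of large degree it is closed in the bundle over $\Pic^d(C)$ with fibres $\PP\Sym^2H^0(L(D_0))$. The conditions $h^0(L)\geq m$ and $\rk q\leq k$ are closed. The same holds for families of curves.
\item[(iii)] A map $f:C\to Q$ with $f^*O(1)=L$ is given by an isotropic $v\in V\otimes H^0(L)$. The function $q_f(x,y)=(v(x),v(y))$ on $C\times C$ is an element of $I(L)$. It is zero if and only if $f(C)$ lies in a linear subspace of $Q$.
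\item[(iv)] Conversely, a nonzero $q\in I(L)$ is a nondegenerate form on $V=V_q^*$. The sections in $V_q$ define a nondegenerate map $f_q:C\to Q$ of degree $d-b$, where $b$ is the degree of the base locus of $V_q$.
\item[(v)] If $\dim Q=n$, then every component of $\Mor_d(C,Q)$ has dimension at least $\chi(f^*T_Q)=n\chi$, see \cite[II.1.2]{Kol}.
\end{enumerate}

\subsection{Limits}
An \emph{orthogonal bundle} is a vector bundle with a nondegenerate symmetric form with values in $O$.

\begin{lemma}\label{limit}
Let $b\mapsto(L_b,[q_b])$ be a morphism from a smooth curve $B^0$ to $\cI(C)$, with $q_b$ of constant rank and $V_{q_b}$ free of base points. After shrinking $B^0$ and passing to a finite cover, there are an orthogonal bundle $\cV$ on the smooth completion $B$, a line bundle $\cL$ on $B\times C$, and an isotropic section $v$ of $\cV\otimes\cL$, such that:\\
{\rm(1)} for $b\in B^0$ the section $v_b$ defines $f_{q_b}$;\\
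{\rm(2)} for every $b\in B$ the function $(v_b(x),v_b(y))$ is not identically zero.
\end{lemma}

\begin{proof}
By (ii) the morphism extends to $B$. Let $\cL$ be a corresponding line bundle and $\pi:B\times C\to B$ the projection. Then $\pi_*\cL$ is a subbundle of $\pi_*\cL(D_0)$, and the $q_b$ span a line subbundle of $\Sym^2\pi_*\cL$. After a finite cover this line bundle is a square, and a twist of $\cL$ makes it trivial. So the $q_b$ form a nowhere vanishing section $q$.

Let $\mathcal S\subset\pi_*\cL$ be the subbundle which is generically the support of $q$. Near a point of $B$ with parameter $t$ we have $q=\sum t^{a_i}s_i^2$ in a suitable frame $s_i$ of $\mathcal S$. After a further cover all $a_i$ are even. The sections $t^{a_i/2}s_i$ span a subsheaf $\cV\subset\mathcal S$ for which $q\in\Sym^2\cV$ is nondegenerate. Thus $\cV\cong\cV^*$ is orthogonal, and the inclusion $\cV\to\pi_*\cL$ is the required section $v$.
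\end{proof}

\section{Orthogonal bundles on a K3 surface}

\subsection{Sheaves on the surface}
Fix a K3 surface $S$ with $\Pic(S)=\ZZ H$, where $H$ is ample and $H^2=2g-2$. Then $|H|$ has dimension $g$, and its general member is a smooth curve of genus $g$. Stability always means slope stability. A semistable sheaf has a Jordan--H\"older filtration. The double duals of its quotients are stable bundles and do not depend on the filtration \cite[\S1.6]{HL}. We call them its \emph{factors}.

\medskip
\noindent{\bf List of properties of $S$.}
\begin{enumerate}
\item[(a)] A torsion free sheaf that is generically generated by global sections has $c_1=mH$ with $m\geq0$. If $m=0$, then its double dual is trivial. (Take the determinant of a generic basis of sections.)
\item[(b)] Let $A$ be a stable bundle of rank $r$ with $c_1=0$. If $r=1$, then $A=O$. If $r\geq2$, then $h^0=h^2=0$, so $c_2(A)\geq2r$ by Riemann--Roch. In both cases $\dim\Ext^1(A,A)=2rc_2-2r^2+2$.

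If $A$ is orthogonal, then $h^0(\Lambda^2A)=h^2(\Lambda^2A)=0$ because $A$ is simple. Hence $h^1(\Lambda^2A)=2e(r,c_2/2)$. In particular $r\neq2$.
\item[(c)] For a coherent sheaf $A$, the pairing $(\alpha,\beta)\mapsto\mathrm{tr}(\alpha\circ\beta)\in H^2(O_S)\cong\mathbb C$ is a symplectic form on $\Ext^1(A,A)$, see \cite{Muk}. For an orthogonal bundle it is nondegenerate on the summand $H^1(\Lambda^2A)$.
\item[(d)] Let $\cF$ be a flat family of sheaves on $S$ over a smooth affine variety $T$. The form (c) and the Kodaira--Spencer map define a 2-form $\omega(\cF)$ on $T$. Up to a universal nonzero constant, it is the component of $\ch_2(\cF)$ in $H^0(\Omega^2_T)\otimes H^2(O_S)$, see \cite[Chapter 10]{HL}. So it is additive in exact sequences, and $\omega(\cF^*)=\omega(\cF)$ for bundles.

It vanishes for a family of line bundles on a fixed smooth curve $C\subset S$. Indeed, the products then factor through $H^2(O_C)=0$.
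\end{enumerate}

\subsection{The bundle $W$ of a map}
Let $C\in|H|$ be smooth, so that $O_C(C)=K$. Let $f:C\to Q\subset\PP(V)$ be a map of degree $d$, with $k=\dim V\geq3$ and with $L$, $v$ as in (iii). Pairing with $v$ gives an exact sequence
\begin{equation}\label{F}
0\to F\to V\otimes O_S\to L\to0 .
\end{equation}
Near a point of $C$, let $s=0$ be an equation of $C$. Choose a frame $e_1,\dots,e_k$ of $V\otimes O_S$ with the following properties: $e_1$ and $e_k$ are isotropic, $(e_1,e_k)=1$, both are orthogonal to $e_2,\dots,e_{k-1}$, and $e_1|_C$ spans the line $f$. Then $F=\langle e_1,\dots,e_{k-1},se_k\rangle$. Define
\[W=F+O_S\cdot s^{-1}e_1=\langle s^{-1}e_1,e_2,\dots,e_{k-1},se_k\rangle\subset V\otimes O_S(C).\]
Any other choice of $e_1$ is, up to a unit, an isotropic vector $e_1+sz$. Isotropy gives $(e_1,z)\in sO_S$, that is, $z\in F$. So $W=W_f$ is well defined. It is an orthogonal bundle, equal to $V\otimes O_S$ outside $C$, and there is an exact sequence
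\begin{equation}\label{W}
0\to F\to W\to K\otimes L^{-1}\to0 .
\end{equation}
The construction works in families of maps.

\begin{lemma}\label{semistable}
{\rm(1)} $c_1(W)=0$ and $c_2(W)=2\chi$.\\
{\rm(2)} The Stiefel--Whitney class $w_2(W)\in H^2(S,\ZZ/2)$ is not zero.\\
{\rm(3)} If $q_f\neq0$, then $W$ is semistable.
\end{lemma}

\begin{proof}
(1) By \eqref{F} and \eqref{W}, $c_1(W)=0$ and $\chi(W)=2k-2\chi$. Riemann--Roch gives $\chi(W)=2k-c_2(W)$.

(2) The bundle $W$ is trivialized outside $C$. On a small loop around $C$ this trivialization differs from a frame of $W$ by $\mathrm{diag}(s^{-1},1,\dots,1,s)$, which is the nontrivial element of $\pi_1(SO(k))$. Hence $w_2(W)$ is the class of $C$ modulo 2. This is not zero, since $H$ is primitive.

(3) Let $A\subset W$ have $c_1(A)=mH$ with $m\geq1$. By \eqref{W} the intersection $A\cap F$ has the same rank as $A$, and its first Chern class is at least $(m-1)H$. It is a subsheaf of $V\otimes O_S$, so its dual is generically generated. By (a) we get $m=1$ and $(A\cap F)^{**}=V_1\otimes O_S$ for a subspace $V_1\subset V$. This sheaf lies in the bundle $F$, so $V_1$ is orthogonal to every $v(x)$.

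On the other hand, $A\not\subset F$ at the generic point of $C$. So there is a rational function with values in $V_1$ whose polar part along $C$ is a nonzero multiple of $v$. Thus $v(x)\in V_1$ for all $x$, and $q_f=0$.
\end{proof}

\subsection{The factors of $W$}

\begin{lemma}\label{factors}
Let $W$ be a semistable orthogonal bundle on $S$ with $c_1=0$. There are stable bundles $A_j$ and stable orthogonal bundles $G_i$, all with $c_1=0$, and a $0$-cycle $\sum n_pp$ with all $n_p\geq2$, such that
\begin{equation}\label{K}
[W]=\sum_j([A_j]+[A_j^*])+\sum_i[G_i]-\sum_pn_p[O_p].
\end{equation}
Outside the points $p$, the bundle $W$ is filtered by subbundles with quotients $A_j,A_j^*,G_i$. There it is topologically the orthogonal sum of the $G_i$ and of the hyperbolic bundles $A_j\oplus A_j^*$.
\end{lemma}

\begin{proof}
Suppose that $W$ has a nonzero isotropic subsheaf with $c_1=0$. Then it has one, say $A$, which is saturated and stable. Both $A$ and $A^\perp$ are locally free. The inclusions
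\[W/A^\perp\subset A^*,\qquad A^\perp/A\subset W_1:=(A^\perp/A)^{**}\]
have finite colength, and $W_1$ is again a semistable orthogonal bundle with $c_1=0$. Let $a$ and $b$ be the two colengths at a point $p$. {\it We claim that $a+b\neq1$.}

If $a=0$, then $A$ is a subbundle at $p$ and $b=0$. Suppose $a=1$, and work in the local ring, with maximal ideal $\mathfrak m=(x,y)$. A summand $A_0\subset A$ of corank 1 is a subbundle of $W$. Replacing $W$ by $A_0^\perp/A_0$, we may assume that $A$ is generated by $\xi=xu_1+yu_2$, where $u_1,u_2$ are part of a frame. Since $\xi$ is isotropic, all $(u_i,u_j)$ lie in $\mathfrak m$. Choose $u_1',u_2'$ with $(u_i,u_j')=\delta_{ij}$. Then
\[A^\perp=\langle u_1,u_2\rangle^\perp\oplus O\sigma,\qquad\sigma=yu_1'-xu_2'.\]
Write $\xi=\kappa+c\sigma$ accordingly. From $cy=(\xi,u_1)\in\mathfrak m^2$ we get $c\in\mathfrak m$. Also $\kappa$ vanishes at $p$, because $\xi$ and $\sigma$ do, and $\langle u_1,u_2\rangle^\perp$ is a subbundle. Hence $\xi\in\mathfrak mA^\perp$, so $A^\perp/A$ is not free and $b\geq1$. This proves the claim.

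Repeat the step with $W_1$ until no nonzero isotropic subsheaf with $c_1=0$ is left. In the remaining bundle take a saturated stable subsheaf $G$ with $c_1=0$. The map $G\to G^*$ given by the form is nonzero, so it is an isomorphism. Thus $G$ splits off orthogonally, and we continue with $G^\perp$.

The last two assertions hold because each $A$ is an isotropic subbundle outside the points $p$.
\end{proof}

Let $r(W)$ be the sum of the ranks of the nontrivial factors of $W$. For $(L,[q])\in\cI(C)$ put $r(q)=r(W_{f_q})$.

\begin{lemma}\label{sections}
Let $W$ be as in Lemma~\ref{factors}. Let $U\subset H^0(W)$ have dimension $h$, and let the form of $W$ have rank $\nu$ on $U$. Then $r(W)\leq\rk W-2h+\nu$.
\end{lemma}

\begin{proof}
By (a) and semistability, $U\otimes O_S\to W$ is injective. Let $U_0\subset U$ be the radical. Then $U\otimes O_S\subset(U_0\otimes O_S)^\perp$. The quotient of $W$ by the latter sheaf embeds in $U_0^*\otimes O_S$ with the same rank, and it has $c_1=0$ by semistability. This exhibits $h+(h-\nu)$ trivial factors.
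\end{proof}

\section{The dimension count}

In this section $C$ is any smooth curve in $|H|$.

\subsection{The factors determine the map}

\begin{proposition}\label{finite}
Let $b\mapsto(L_b,[q_b])$ be a morphism $B^0\to\cI(C)$ as in Lemma~\ref{limit}, with $B^0$ connected. Suppose that the bundles $A_j$, $G_i$ and the points $p$ which Lemma~\ref{factors} attaches to $W_{f_{q_b}}$ do not depend on $b$. Then the morphism is constant.
\end{proposition}

\begin{proof}
Take $B,\cV,\cL,v$ from Lemma~\ref{limit}. The section $v$ has finitely many zeros, all lying over $B\setminus B^0$. Outside them we modify $\cV\otimes O_{B\times S}$ along $B\times C$, as in \S2.2, and obtain an orthogonal bundle $\cW$. Outside a finite set, its fibre over $b$ is the bundle $W_b$ of the map defined by $v_b$. By Lemma~\ref{limit}(2) and Lemma~\ref{semistable}(3), \emph{every} $W_b$ is semistable.

Let $D\in|aH|$ be a general curve, with $a\gg0$. It avoids the points $p$ and the zeros of all $v_b$, and it meets $C$ transversally in points $x_1,\dots,x_\ell$. By the theorem of Mehta and Ramanathan \cite[Theorem 7.2.1]{HL}, the $A_j$, the $G_i$ and the finitely many $W_b$ with $b\notin B^0$ restrict to semistable bundles on $D$.

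Thus $\cW|_{B\times D}$ is a family of semistable bundles on $D$ with trivial determinant. Its members over $B^0$ are S-equivalent, so the induced map from $B$ to the moduli space is constant. For a line bundle $\theta$ of degree $g(D)-1$ on $D$, the determinant of the cohomology of $\cW\otimes\theta$ is pulled back from the moduli space \cite{DN}. So it has degree 0 on $B$. As $c_1(\cW)$ is numerically trivial, Grothendieck--Riemann--Roch gives $\ch_2(\cW|_{B\times D})=0$.

Put $\cL_x=\cL|_{B\times x}$, and let $\delta$ be the common degree of these bundles. Restricting \eqref{F} and \eqref{W} to $B\times D$ gives
\[[\cW]=[\cV]-\sum_i[\cL_{x_i}]+\sum_i[\cL_{x_i}^{-1}].\]
Hence $\ch_2(\cW|_{B\times D})=-2\ell\delta$, and $\delta=0$.

For $x,y\in C$ the function $b\mapsto(v_b(x),v_b(y))$ is now a section of the bundle $\cL_x\otimes\cL_y$ of degree 0. It vanishes everywhere or nowhere. So the divisor of $(v_b(x),v_b(y))$ on $B\times C\times C$ is pulled back from $C\times C$. This divisor determines $L_b$ and $[q_b]$.
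\end{proof}

\subsection{The factors move isotropically}

\begin{proposition}\label{count}
Let $Y\subset\cI(C)$ be irreducible and locally closed. On a dense open subset of $Y$ the number $r(q)$ has a constant value $r$, and
\[3\leq r\leq\chi,\qquad\dim Y\leq e(r,\chi).\]
\end{proposition}

\begin{proof}
We may shrink $Y$ so that the rank of $q$ and the degree $b$ of the base locus of $V_q$ are constant. Removing the base locus lowers $\chi$ by $b$, lowers $\dim Y$ by at most $b$, and does not change $f_q$. Since $e(r,\chi-b)+b\leq e(r,\chi)$ for $r\geq3$, we may assume $b=0$.

Carry out the proof of Lemma~\ref{factors} over an algebraic closure of the function field of $Y$, and spread out. This gives a smooth affine variety $T$, quasi-finite and dominant over $Y$, on which all the sheaves and exact sequences of that proof form flat families. So the $A_j$ and $G_i$ are families of stable bundles, the points $p$ are morphisms $T\to S$, and $r(q)$ is constant. Let $\Psi$ be the resulting morphism from $T$ to a product of moduli spaces of stable bundles and copies of $S$. By Proposition~\ref{finite} it has finite fibres. So at a general point of $T$ its differential is an injection of the tangent space into
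\[\Theta=\bigoplus_j\Ext^1(A_j,A_j)\oplus\bigoplus_iH^1(\Lambda^2G_i)\oplus\bigoplus_p\Ext^1(O_p,O_p).\]
By \eqref{F}, \eqref{W} and (d), the family $W$ has $\omega(W)=0$. Then \eqref{K} gives
\[2\sum_j\omega(A_j)+\sum_i\omega(G_i)-\sum_pn_p\,\omega(O_p)=0 .\]
By (c), the left side is the pullback of a symplectic form on $\Theta$. Therefore $\dim Y\leq\frac12\dim\Theta$.

It remains to estimate $\frac12\dim\Theta$. Trivial factors contribute nothing. Call a nontrivial $G_i$, or a sum $A_j\oplus A_j^*$ with $A_j$ nontrivial, a \emph{piece}. By (b), a piece of rank $r'$ with $c_2=2x'$ has $x'\geq r'$. It contributes $e(r',x')$ in the first case, and $r'x'/2-r'^2/4+1$ in the second. Both numbers are at most $(r'+1)x'-\binom{r'}2$.

At least one $G_i$ is nontrivial. Otherwise $w_2(W)$ would vanish outside a finite set, since $w_2(A_j\oplus A_j^*)\equiv c_1(A_j)=0$, and this contradicts Lemma~\ref{semistable}(2). Such a $G_i$ has rank $\geq3$, by (b). Start with it and add the other pieces one at a time. For $x_0\geq r_0\geq3$ we have
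\begin{align*}
e(r_0+r',x_0+x')-e(r_0,x_0)&=(r_0+r'-2)x'+r'(x_0-r_0)-\tbinom{r'}2\\
&\geq(r'+1)x'-\tbinom{r'}2 .
\end{align*}
So the pieces together contribute at most $e(r,x)$, where $2x$ is the sum of their second Chern classes, and $x\geq r\geq3$.

By \eqref{K} and Lemma~\ref{semistable}(1), $2\chi=2x+\sum n_p$. As all $n_p\geq2$, there are at most $\chi-x$ points, and each contributes 1. Thus $r\leq x\leq\chi$ and
\[\dim Y\leq e(r,x)+\chi-x\leq e(r,\chi).\qedhere\]
\end{proof}

\section{Special line bundles}

Proposition~\ref{count} takes no account of the sections of $L$ outside $V_q$. To control them we let $C$ move in $|H|$.

\subsection{Extending a quadratic relation to $S$}\label{ext}
Let $C\in|H|$ be smooth, and let $L\in\Pic^d(C)$ have $h^1(L)=h\geq1$ and $h^0(L)=m=\chi+h$. Put $U=H^0(K\otimes L^{-1})=\Ext^1_S(L,O_S)$ and form the universal extension
\begin{equation}\label{N}
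0\to U^*\otimes O_S\to N\to L\to0 .
\end{equation}
By Serre duality the map $H^1(L)\to U^*\otimes H^2(O_S)$ is an isomorphism. So $H^1(N)=H^2(N)=0$ and $h^0(N)=m+h$.

The sheaf $N$ is torsion free. Indeed, a nonzero torsion subsheaf would be some $L(-D)$ over which \eqref{N} splits, whereas $U\to\Ext^1_S(L(-D),O_S)=H^0(K\otimes L^{-1}(D))$ is injective. Further $c_1(N)=H$ and $\Hom(N,O_S)=H^2(N)^*=0$. By (a), every nonzero torsion free quotient of $N$ has $c_1\geq H$. Hence $N$ is stable, and so it is simple.

Put $X=H^0(N)^*$ and $E=H^0(L)^*\subset X$, so that $X/E=U$. There is an inclusion $N\subset U^*\otimes O_S(C)$, which induces the multiplication map $L\to U^*\otimes K$. So each $u\in U$ defines a vector of rational functions
\[Z(u)\in X\otimes H^0(O_S(C)),\]
linear in $u$. Its image in $X/E$ is the constant $u$. Its polar part along $C$ is $u\cdot v$, where $v\in E\otimes H^0(L)$ is the tautological element. We view $\Sym^2H^0(N)$ as the space of quadratic forms on $X$. A form $\tilde q$ maps to zero in the generic fibre of $\Sym^2N$ if and only if $\tilde q(Z(u))=0$ for all $u$. We then call $\tilde q$ a \emph{relation on $N$}.

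\begin{lemma}\label{lift}
Restriction to $E$ is a bijection from the relations on $N$ to $I(L)$.
\end{lemma}

\begin{proof}
The double pole of $\tilde q(Z(u))$ along $C$ is $u^2\tilde q(v)$. So relations restrict to elements of $I(L)$.

Let $q'$ be any form on $X$ whose restriction lies in $I(L)$. Locally $Z(u)=s^{-1}a(u)\tilde v+z(u)$, where $\tilde v$ extends $v$, and $a(u)$, $z(u)$ are regular and linear in $u$. Moreover $q'(\tilde v)=sc$ with $c$ regular. So $q'(Z(u))$ has at most a simple pole, with polar part
\[s^{-1}a(u)\big(a(u)c+2q'(\tilde v,z(u))\big).\]
This equals $u\cdot y(u)$ for a unique $y\in U^*\otimes H^0(L)$.

The forms that vanish on $E$ make up $U^*\cdot H^0(N)$. For these, $y$ is the image of the form in $U^*\cdot H^0(N)/\Sym^2U^*=U^*\otimes H^0(L)$. So we can change $q'$ by such a form, uniquely modulo $\Sym^2U^*$, to get $y=0$. Then $q'(Z(u))$ has no poles, so it is a constant quadratic function of $u$. It is removed by a unique element of $\Sym^2U^*$.
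\end{proof}

Fix a relation $\tilde q\neq0$ on $N$, of rank $R$. Let $U'\subset H^0(N)$ be a subspace of dimension $h$ such that $U'\otimes O_S\to N$ is injective and its determinant defines a smooth curve $C'\in|H|$. This is an open condition on $U'$, satisfied by $U^*$. The cokernel is then a line bundle $L'$ of degree $d$ on $C'$. Since $H^1(N)=H^2(N)=0$, we have $h^1(L')=h$, and $N$ is the universal extension of $L'$. By Lemma~\ref{lift}, $\tilde q$ restricts to a nonzero $q'\in I(L')$. The triple $(C',L',[q'])$ determines $(N,[\tilde q],U')$ up to isomorphism.

\begin{lemma}\label{generic}
For general $U'$ one has $r(q')\leq R-2h$.
\end{lemma}

\begin{proof}
The subspace $E'=H^0(L')^*\subset X$ is general of dimension $m$. So $q'=\tilde q|_{E'}$ has rank $k'=\min(R,m)$, and there is an orthogonal decomposition $X=E'\oplus U''$. Indeed, if $R\geq m$ we take the orthogonal complement, and if $R\leq m$ we take $U''$ inside the radical. The form has rank $R-k'$ on $U''$.

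Identify $U''$ with $X/E'$, and let $Z$ be defined for $(C',L')$. Let $Z_1(u)$ be the image of $Z(u)-u$ in $V_{q'}^*=E'/\mathrm{rad}(q')$. From $\tilde q(Z(u))=0$ we get that $(Z_1(u),Z_1(u))=-\tilde q(u)$ is constant.

Let $u\neq0$. At the generic point of $C'$, in the frame of \S2.2 for $f_{q'}$, we have $Z_1(u)=s^{-1}ae_1+z$ with $a$ a unit and $z$ regular. As $(Z_1(u),Z_1(u))$ is regular, $(e_1,z)$ is divisible by $s$. So $Z_1(u)$ is a nonzero section of $W=W_{f_{q'}}$. We have found an $h$-dimensional space of sections of $W$ on which the form has rank $R-k'$. Lemma~\ref{sections} gives $r(q')\leq k'-2h+R-k'$.
\end{proof}

\subsection{The family of all quadrics}

\begin{theorem}\label{bound}
Fix $g\geq2$ and $d$. Let $C$ be a general curve in $|H|$, or a general curve of genus $g$. If $\chi\leq2$, then $\cI(C)$ is empty. For all $m\geq k\geq3$,
\[\dim\{(L,[q])\in\cI(C)\ |\ h^0(L)\geq m,\ \rk q\leq k\}\ \leq\ \frac{\chi(\chi-3)}2-\binom{m-k+1}2 .\]
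\end{theorem}

The first assertion is Teixidor's theorem \cite{Tei}.

\begin{proof}
By (ii) these loci are proper over the base of a family of curves. By semicontinuity it therefore suffices to treat a general $C\in|H|$. The first assertion follows from Proposition~\ref{count}.

Consider the variety of triples $(C,L,[q])$ with $C\in|H|$ smooth, and divide it into finitely many irreducible strata. We may discard the strata that do not dominate $|H|$. The bound decreases with $m$ and increases with $k$. So it suffices to prove
\[\dim T-g\leq\tau-\tbinom{m-k+1}2\]
for a dominant stratum $T$ on which $h^0(L)=m$ and $\rk q=k$. If $h=m-\chi$ is zero, this is Proposition~\ref{count}, because $r\leq k\leq\chi$.

Let $h\geq1$. After shrinking $T$ and passing to an \'etale cover, the objects $N$ and $\tilde q$ of \S\ref{ext} form a family over $T$. We may assume that the numbers
\[z=\dim\mathrm{rad}(\tilde q)=m+h-R,\qquad t=\dim(E\cap\mathrm{rad}(\tilde q))\]
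are constant. Put $c=m-k-t$. The image of $E$ in the nondegenerate space $X/\mathrm{rad}(\tilde q)$ has dimension $m-t$, and its radical has dimension $c$. Hence
\begin{equation}\label{ineq}
t\leq z,\qquad c\leq R-(m-t)=h-z+t .
\end{equation}
Let $\Sigma$ be the set of $m$-dimensional subspaces of $X$ with these values of $t$ and $c$. The first value is a Schubert condition, and the second is a corank condition on a symmetric matrix. So the codimension of $\Sigma$ in the Grassmannian is
\[\gamma=t(h-z+t)+\tbinom{c+1}2 .\]

Let $\mathcal G$ be the open subset of the Grassmann bundle over $T$ formed by the subspaces $U'$ allowed in \S\ref{ext}. Map $\mathcal G$ to the variety of triples by $(C',L',[q'])$, and let $T'$ be the image. It is irreducible and dominates $|H|$.

Two points in one fibre of $\mathcal G\to T'$ have isomorphic $(N,[\tilde q])$, and the isomorphism is unique up to a scalar because $N$ is simple. It carries the subspace $E$ of the second point to a member of the set $\Sigma$ of the first. This member determines the second point up to finitely many choices. So the fibres have dimension at most $\dim\Sigma$, and
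\[\dim T'\geq\dim T+\gamma .\]

Apply Proposition~\ref{count} to the fibre of $T'$ over a general curve. By Lemma~\ref{generic} we have $r\leq R-2h=\chi-z$ there. Hence
\[\dim T'-g\leq e(\chi-z,\chi)=\tau-\tbinom{z+1}2 .\]
Finally, \eqref{ineq} gives
\[\tbinom{z+1}2+\gamma\ \geq\ \tbinom{t+1}2+tc+\tbinom{c+1}2\ =\ \tbinom{t+c+1}2\ =\ \tbinom{m-k+1}2 .\]
The last three displays together prove the theorem.
\end{proof}

\section{The Brill--Noether theorem and the ruled surfaces}

Now $C$ is a general curve of genus $g\geq2$.

\subsection{Linear series on a quadric}
Let $\cI_{j,i}$ be the variety of triples $(L,M,[q])$, where $M\subset H^0(L)$ has dimension $j$ and $q\in I(L)\cap\Sym^2M$ has rank $i$.

\begin{proposition}\label{series}
For $3\leq i\leq j\leq\chi+1$, the variety $\cI_{j,i}$ is empty or has pure dimension $e(j,\chi)-\binom{j-i+1}2$.
\end{proposition}

\begin{proof}
Consider the part where $h^0(L)=m$, so that $m\geq\max(j,\chi)$. The space $M\supset V_q$ depends on $(j-i)(m-j)$ parameters. By Theorem~\ref{bound} this part has dimension at most
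\[\tau-\tbinom{m-i+1}2+(j-i)(m-j)=\tau-\tbinom{m-j+1}2-\tbinom{j-i+1}2 .\]
Since $j\leq\chi+1$, we have $\binom{m-j+1}2\geq\binom{\chi-j+1}2$. This gives the upper bound.

Every component of $G^{j-1}_d(C)$ has dimension at least $g-j(j-\chi)$. The tensors of rank $i$ form a smooth subvariety of $\PP\Sym^2M$ of dimension $\binom{j+1}2-1-\binom{j-i+1}2$. As $H^1(L^2)=0$, the condition $q\in I(L)$ is given by $2\chi+g-1$ equations. This gives the same number as a lower bound for every component.
\end{proof}

The following is the injective case of the strong maximal rank conjecture for quadrics, for $d\geq g+r-1$. We take the conjecture in the form of \cite{Rob}, where there is no upper bound on $\rho$.

\begin{corollary}\label{smrc}
Let $r\geq4$, $\rho(g,r,d)\geq0$, $d\geq g+r-1$ and $\binom{r+2}2\leq2d+1-g$. The locus of $(L,M)\in G^r_d(C)$ for which $\Sym^2M\to H^0(L^2)$ is not injective is nonempty and has pure dimension
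\[\rho(g,r,d)-1-\Big(2d+1-g-\tbinom{r+2}2\Big).\]
\end{corollary}

\begin{proof}
This number equals $e(r+1,\chi)$. The locus is the image of $\bigcup_i\cI_{r+1,i}$, so Proposition~\ref{series} gives the upper bound. It is determinantal, which gives the lower bound for each component. It is nonempty by \eqref{lian}.
\end{proof}

\subsection{Maps to a smooth quadric}
Let $Q\subset\PP(V)$ have dimension $n\geq3$, and put $k=n+2$. A map $f:C\to Q$ has \emph{type} $(j,i)$ if it spans a $\PP^{j-1}$ and $q_f$ has rank $i$. Then $i$ is the rank of the form on the span, and $i=0$ or $i\geq3$.

\begin{theorem}\label{main}
Let $d\geq g+n$.\\
{\rm(1)} For $i\geq3$, the maps of degree $d$ and type $(j,i)$ form a set which is empty or has pure dimension
\[n\chi-(n+2-j)(\chi-j)-\binom{j-i+1}2 .\]
{\rm(2)} Every component of $\Mor_d(C,Q)$ that does not consist of maps into linear subspaces of $Q$ has dimension $n\chi=n(d+1-g)$.\\
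{\rm(3)} The general member of such a component is nondegenerate, except that for $d=g+n$ it may span a smooth hyperplane section of $Q$.
\end{theorem}

\begin{proof}
(1) The hypothesis says $k\leq\chi+1$, so Proposition~\ref{series} applies to all $j\leq k$. A map of type $(j,i)$ gives a point $(L,M,[q])$ in the open subset of $\cI_{j,i}$ where $M$ has no base points. For a fixed representative $q$, the maps over this point correspond, up to sign, to the isometric embeddings $(M^*,q)\to V$. If there are such embeddings, they form a smooth variety of dimension $jk-\binom{j+1}2$, which up to isomorphism depends only on $j$, $i$, $k$. So we have a fibre bundle. Now use
\[e(j,\chi)+jk-\tbinom{j+1}2=(k-2)\chi-(k-j)(\chi-j).\]

(2) and (3). The number in (1) is at most $n\chi$, because $j<k$ implies $j\leq\chi$. Equality holds only for $i=j=k$ and for $i=j=\chi=k-1$. On the other hand, every component has dimension at least $n\chi$, by (v).
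\end{proof}

\subsection{Ruled surfaces}
By a ruled surface of degree $d$ with base $C$ we mean a map $f:C\to Gr(2,4)$ of degree $d$. The image lies in a linear subspace of $Gr(2,4)$ exactly when the lines pass through one point or lie in one plane. Moreover, $P(f)$ lies in the tangent space at a line exactly when all rulings meet that line \cite[\S1.1]{PPT}.

\begin{corollary}\label{ruled}
Let $d\geq g+4$.\\
{\rm(1)} The ruled surfaces of degree $d$ with base $C$, other than cones and planes, form a family of pure dimension $4(d+1-g)$. Each of the six types in the table of the introduction is empty or has the pure dimension stated there.\\
{\rm(2)} If $d\geq g+5$, then each of these surfaces is a limit of surfaces that lie in no linear complex. If $d=g+4$, then surfaces lying in no linear complex exist if and only if $g\geq6$.\\
{\rm(3)} The pairs $(\mathcal E,M)$, where $\mathcal E$ is a stable bundle of rank $2$ and degree $d$ on $C$ and $M\subset H^0(\mathcal E)$ is a generating subspace of dimension $4$, form a family which is empty or has the expected pure dimension $4d-4g-11$.
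\end{corollary}

\begin{proof}
Take $n=4$ in Theorem~\ref{main}. Since $j-i\leq6-j$, the possible types are $(6,6)$, $(5,5)$, $(5,4)$, $(4,4)$, $(4,3)$ and $(3,3)$. The tangent spaces containing $P(f)$ correspond to the points of $P(f)^\perp\cap Gr(2,4)$. This identifies the six types with the rows of the table, and proves (1). Part (2) follows from Theorem~\ref{main}(3), together with \eqref{lian} and the Brill--Noether theorem.

A pair as in (3), with a basis of $M$, defines a ruled surface. It is not a plane, since $M$ injects into $H^0(\mathcal E)$. It is not a cone, since $\mathcal E$ has no trivial quotient. These surfaces form an open subset of $\Mor_d(C,Gr(2,4))$. The group $PGL_4$ acts freely on this subset because $\mathcal E$ is simple, and the orbits are the isomorphism classes of pairs. So the dimension is $4\chi-15=4d-4g-11$.
\end{proof}

\subsection{The remaining degrees}

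\begin{observation}
For $d<g+n$, the nondegenerate maps $C\to Q$ of degree $d$ form a family of dimension at most $n(d+1-g)+\binom{g+n+1-d}2$.
\end{observation}

\begin{proof}
Theorem~\ref{bound} with $m=k$ bounds the dimension by $\tau+\binom k2$. This equals $n\chi+\binom{k-\chi}2$.
\end{proof}

The proof of Theorem~\ref{main} applies equally to a general curve in $|H|$, and for such curves the hypothesis $d\geq g+n$ cannot be weakened in general. Indeed, by Farkas and Popa \cite{FP}, a general K3 section of genus 10 has a $g^4_{12}$ whose image lies on a quadric. Here $\chi=3$, so by Theorem~\ref{bound} the quadric has rank 5 and the series has no base points. This is a nondegenerate map to a three-dimensional quadric with $d=g+n-1$. Its orbit has dimension 10, whereas the expected dimension is 9.

Removing the excess term for a general curve therefore requires leaving the locus of K3 sections. For ruled surfaces in $\PP^3$ the degrees not decided here are $g+2$ and $g+3$.

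\end{document}
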